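\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\title{On the small ball problem for the Brownian sheet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\card}{\operatorname{card}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}

\begin{document}

\begin{abstract}
Let $W$ be the Brownian sheet on $[0,1]^d$. We show that
\[ -\log \PP\{\sup |W| \leq \epsilon\} \sim \epsilon^{-2}\log^{2d-1}(1/\epsilon) \]
for every $d \geq 2$. The new part is the lower bound for $d \geq 3$, and it settles the small ball problem for the sheet. The same argument determines, in every dimension, the order of the combinatorial discrepancy of axis-parallel boxes (Tusn\'ady's problem) and of Euclidean balls.
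\end{abstract}

\maketitle

\section{Introduction}

Fix a dimension $d \geq 2$. The \emph{Brownian sheet} is the continuous centred Gaussian process $W$ on $[0,1]^d$ with covariance $\E[W(x)W(y)] = \prod_i \min\{x_i,y_i\}$. Its \emph{small ball problem} asks for the order of magnitude of
\[ \Lambda_d(\epsilon) := -\log \PP\Big\{ \sup_{x \in [0,1]^d} |W(x)| \leq \epsilon \Big\} \]
as $\epsilon \to 0$. Through the work of Kuelbs and Li \cite{KL}, this is also a question about the metric entropy, in the uniform norm, of functions with a mixed derivative in $L^2$; see \cite{DTU}. The best earlier results known to us are these:
\begin{itemize}
\item Replacing the supremum by the $L^2$-norm gives $\Lambda_d(\epsilon) \gtrsim \epsilon^{-2}\log^{2d-2}(1/\epsilon)$, by a theorem of Cs\'aki \cite{Cs}.
\item Dunker, K\"uhn, Lifshits and Linde \cite{DKLL} proved that
\begin{equation}\label{upper} \Lambda_d(\epsilon) \lesssim \epsilon^{-2}\log^{2d-1}(1/\epsilon), \qquad 0 < \epsilon < 1/2. \end{equation}
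\item For $d = 2$, Talagrand \cite{Ta} showed that the exponent $2d - 1 = 3$ is the right one. Temlyakov \cite{Te} found an approach through Riesz products.
\item For $d \geq 3$, Bilyk, Lacey and Vagharshakyan \cite{BL,BLV} raised Cs\'aki's exponent to $2d - 2 + \eta$, with a small $\eta = \eta(d) > 0$.
\end{itemize}
It has been conjectured that \eqref{upper} is sharp in all dimensions. We confirm this.

\begin{thm}\label{main} For $d \geq 2$ and $0 < \epsilon < 1/2$, we have $\Lambda_d(\epsilon) \sim \epsilon^{-2}\log^{2d-1}(1/\epsilon)$.
\end{thm}

The method also closes two gaps in discrepancy theory. For a family $\calF$ of subsets of $\R^d$, write
\[ \disc(N,\calF) := \max_{\card X \leq N} \ \min_{\chi \colon X \to \{-1,1\}} \ \max_{F \in \calF} \Big| \sum_{p \in X \cap F} \chi(p) \Big|, \]
where $X$ ranges over subsets of $\R^d$. The book \cite{Ma} contains the background.
\begin{itemize}
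\item The case of axis-parallel boxes is \emph{Tusn\'ady's problem}. Matou\v{s}ek, Nikolov and Talwar \cite{MNT} proved a lower bound of order $\log^{d-1}N$, and Nikolov \cite{Ni} an upper bound of order $\log^{d-1/2}N$.
\item For Euclidean balls, a lower bound of order $N^{1/2-1/(2d)}$ follows from Alexander's theorem on half-spaces \cite{Al}. Matou\v{s}ek, Welzl and Wernisch \cite{MWW} proved an upper bound of order $N^{1/2-1/(2d)}\sqrt{\log N}$.
\end{itemize}

\begin{thm}\label{mainDisc} Both upper bounds are sharp: for $d \geq 2$ and $N \geq 2$,
\[ \disc(N,\textup{boxes}) \sim \log^{d-1/2}N \quad \text{and} \quad \disc(N,\textup{balls}) \sim N^{\frac12-\frac{1}{2d}}\sqrt{\log N}. \]
\end{thm}

Here is a sketch of the proof of Theorem \ref{main}. The dyadic boxes of volume $2^{-m}$ come in $M \sim m^{d-1}$ shapes, so there are $n = M2^m$ of them. Their contribution to $W$ is a multiple of $\sum_R g_R\phi_R$, where the $g_R$ are independent Gaussians and $\phi_R$ is a tent of height one over the box $R$. At a typical point this sum has size $\sqrt{M}$. We have to show that the probability of its staying everywhere below $c\sqrt{mM}$ is at most $e^{-cn}$.

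The papers \cite{Ta,BL,BLV} bound the maximum of such a sum from below for \emph{every} choice of coefficients. For $d \geq 3$, the sharp form of that bound is the conjectural ``small ball inequality'', which we do not prove. Less is enough. It suffices to find $e^{cn}$ coefficient vectors of length $\lesssim \sqrt{n}$ whose sums are $\gtrsim \sqrt{mM}$ apart in the uniform norm.

To find them, we use the scheme by which Orponen \cite{Or} built sets of optimal tube-occupancy: choose points at random, count their clusters in expectation at all dyadic scales at once, and remove the offending points. For us, dyadic boxes take the place of tubes. We choose $s \sim n/m$ random points, and at each chosen point $x$ we place the spike $\pm\sum_R \phi_R(x)\phi_R$, of height $\sim M$. Two spikes interfere when their centres share many boxes. Such clusters do occur, but their total effect is governed by a convergent geometric series. After the damaged points have been removed, at least half remain. The sum of the spikes is large at the remaining points, and it is small outside a set of measure $e^{-cm}$. It therefore records $\sim m$ bits of information about each remaining point, and $\sim n$ bits in all. A second round of random choice and removal, applied to entire configurations, now produces the $e^{cn}$ separated sums.

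This part of the argument uses no geometry, so we carry it out for general vectors in Section \ref{lemmaSection}. The geometric series is summed in Section \ref{sheetSection}. Theorem \ref{mainDisc} is proved in Section \ref{discSection}, from the observation that a set system of small discrepancy has no room for so many separated vectors.

As for notation, $a \lesssim b$ stands for $a \leq Cb$ with $C = C(d)$, and $a \sim b$ stands for $a \lesssim b \lesssim a$. The standard Gaussian measure on the Euclidean space at hand is $\gamma$, and that on a subspace $E$ is $\gamma_E$. Dyadic intervals are half-open, and $[0,y] := \prod_i [0,y_i]$.

\section{Acknowledgements}

Several ideas below are borrowed. The selection and removal scheme comes from \cite{Or}, where it is traced to Carbery \cite{Ca} and to Koml\'os, Pintz and Szemer\'edi \cite{KPS}. Its second application is the expurgation argument of coding theory. Sparse signed sums are a classical source of separated sets \cite{Sc}, and the passage from separated sets to small ball estimates is that of \cite{KL}. The reduction to boxes of a single volume follows \cite{Ta}. Lower bounds for hereditary discrepancy by rounding and volume go back to \cite{LSV}, and finite differences are used as in \cite{CMS}.

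\section{Main lemma}\label{lemmaSection}

We need four standard facts about Gaussian measures. Let $\|\cdot\|$ be a seminorm on a $k$-dimensional Euclidean space, and let $K = \{a : \|a\| \leq r\}$.
\begin{itemize}
\item[(G1)] $\gamma(K + z) \geq e^{-|z|^2/2}\gamma(K)$ for all $z$. Indeed, by symmetry, the left side equals $e^{-|z|^2/2}\int_K \cosh\ip{a}{z} \, d\gamma(a)$.
\item[(G2)] If a Borel set $G$ has $\|\cdot\|$-diameter at most $r$, then $\gamma(G) \leq \gamma(K)$. This follows from Anderson's inequality $\gamma(K + z) \leq \gamma(K)$, see \cite{An}.
\item[(G3)] $\gamma(tK) \geq t^k\gamma(K)$ for $0 < t \leq 1$, by a change of variables.
\item[(G4)] If $\xi_1,\ldots,\xi_L$ are centred Gaussian variables of variance at most $V$, then $\E\max_i |\xi_i| \leq \sqrt{2V\log(2L)}$.
\end{itemize}

\begin{lemma}\label{mainLemma} Let $\sigma$ be a probability measure on a finite set $\Omega \subset \R^n$, where $1 \leq |w|^2 \leq B$ for all $w \in \Omega$. Let $\lambda \geq 200$ and $D \geq 4\lambda$, and assume that
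\begin{equation}\label{clusters} \int \ip{v}{w}^2 e^{\lambda|\ip{v}{w}|} \, d\sigma(v) \leq \frac{1}{D}, \qquad w \in \Omega. \end{equation}
Then the seminorm $\|a\|_\Omega := \max_{w \in \Omega}|\ip{a}{w}|$ satisfies
\[ \gamma\Big\{ a \in \R^n : \|a\|_\Omega \leq \tfrac{1}{100}\sqrt{\lambda/B} \Big\} \leq e^{-D/640}. \]
\end{lemma}

\begin{proof} Put $s := \lfloor D/(4\lambda) \rfloor$, so that $s \geq 1$ and $s \geq D/(8\lambda)$. A \emph{sample} consists of vectors $v_1,\ldots,v_s$ with law $\sigma$ and uniform signs $\varepsilon_1,\ldots,\varepsilon_s$, all independent. Its \emph{sum} is $Z := \sum_i \varepsilon_i v_i$. Since $\cosh t \leq 1 + t^2e^{|t|}/2$, the assumption \eqref{clusters} gives
\[ \E e^{\pm\lambda\ip{Z}{w}} \leq \Big(1 + \frac{\lambda^2}{2D}\Big)^s \leq e^{\lambda/8}, \qquad w \in \Omega. \]
By Markov's inequality,
\begin{equation}\label{tail} \PP\{ |\ip{Z}{w}| > 1/4 \} \leq 2e^{-\lambda/8} =: \rho, \qquad w \in \Omega. \end{equation}
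The same bound holds if one term is omitted from $Z$.

\subsection{Removing points} Call an index $i$ \emph{damaged} if $|\ip{Z - \varepsilon_iv_i}{v_i}| > 1/4$. Conditioning on $v_i$, we see that this has probability at most $\rho$. We discard the damaged indices. The others satisfy
\begin{equation}\label{spike} |\ip{Z}{v_i}| \geq |v_i|^2 - 1/4 \geq 3/4. \end{equation}
Let $\Omega(Z) := \{w \in \Omega : |\ip{Z}{w}| > 1/4\}$, and call the sample \emph{good} if
\begin{itemize}
\item[(a)] at least $s/2$ indices are undamaged,
\item[(b)] $\sigma(\Omega(Z)) \leq 10\rho$, and
\item[(c)] $|Z|^2 \leq 10sB$.
\end{itemize}
We have $\E\sigma(\Omega(Z)) \leq \rho$ by \eqref{tail}, and $\E|Z|^2 \leq sB$. So, by Markov's inequality, a sample fails to be good with probability at most $2\rho + 1/10 + 1/10 \leq 1/4$.

\subsection{Removing samples} Let $S$ and $S'$ be independent samples with sums $Z$ and $Z'$. Say that $S$ \emph{clashes} with $S'$ if $S'$ is good, and the vectors of $S$ satisfy $v_i \in \Omega(Z')$ for at least $s/2$ indices $i$. Condition on $S'$, and sum over the possible sets of indices. By (b), a clash has probability at most
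\[ 2^s(10\rho)^{s/2} = (80e^{-\lambda/8})^{s/2} \leq e^{-\lambda s/20}, \]
where we used $80 \leq e^{\lambda/40}$.

Now draw $L := \lfloor e^{\lambda s/20}/4 \rfloor$ independent samples. Remove every sample which is not good, and every sample which clashes with another one. The expected number of removals is at most $L/4 + L^2e^{-\lambda s/20} \leq L/2$. We may therefore fix an outcome in which the number of surviving samples is at least
\[ L/2 \geq e^{\lambda s/20}/16 \geq e^{\lambda s/40}. \]

Let $S$ and $S'$ be two of the survivors. At least $s/2$ indices of $S$ are undamaged, and fewer than $s/2$ satisfy $v_i \in \Omega(Z')$. Hence some $v_i$ satisfies both \eqref{spike} and $|\ip{Z'}{v_i}| \leq 1/4$. This shows that
\begin{equation}\label{separation} \|Z - Z'\|_\Omega \geq 1/2. \end{equation}

\subsection{Disjoint translates} Let $\theta := \frac{1}{20}\sqrt{\lambda/B}$ and $K := \{a : \|a\|_\Omega \leq \theta/5\}$. By \eqref{separation}, the translates $K + \theta Z$ corresponding to the survivors are pairwise disjoint. By (c), we have $|\theta Z|^2/2 \leq \lambda s/80$. Thus (G1) gives
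\[ 1 \geq e^{\lambda s/40}e^{-\lambda s/80}\gamma(K), \]
and $\gamma(K) \leq e^{-\lambda s/80} \leq e^{-D/640}$, as claimed. \end{proof}

\section{Proof of Theorem \ref{main}}\label{sheetSection}

For a dyadic interval $I \subset [0,1)$, let $h_I$ be the function equal to $1$ on the left half of $I$, to $-1$ on the right half, and to $0$ elsewhere. For a dyadic box $R = I_1 \times \cdots \times I_d$, put $h_R(x) := \prod_i h_{I_i}(x_i)$.

Fix a large integer $m$, and let $\calR$ be the family of dyadic boxes in $[0,1)^d$ of volume $2^{-m}$. Every point of $[0,1)^d$ lies in exactly
\[ M := \binom{m+d-1}{d-1} \sim m^{d-1} \]
of them, and $n := \card\calR = M2^m$. For $R \in \calR$, define $\phi_R$ by
\begin{equation}\label{tent} \int_{[0,x]} h_R = 2^{-m-d}\phi_R(x). \end{equation}
This is a product of one-dimensional tents of height one. In particular, $0 \leq \phi_R \leq \1_R$ and $\int \phi_R = 2^{-m-d}$.

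Let $\Gamma$ be the set of centres of the dyadic cubes of side-length $2^{-m-1}$ in $[0,1)^d$. For $Y \subset \Gamma$ and $a \in \R^{\calR}$, write
\[ \|a\|_Y := \max_{y \in Y} \Big| \sum_{R \in \calR} a_R\phi_R(y) \Big|. \]
Theorem \ref{main} needs only the case $Y = \Gamma$ of the next lemma. The general case will be used in Section \ref{discSection}.

\begin{lemma}\label{tentLemma} There is $c = c(d) > 0$ such that the following holds for all large $m$. If $Y \subset \Gamma$ and $\card Y \geq (1 - 2^{-d-2})\card\Gamma$, then
\[ \gamma\{ a \in \R^{\calR} : \|a\|_Y \leq c\sqrt{mM} \} \leq e^{-cn}. \]
\end{lemma}

\begin{proof} On a dyadic cube of side-length $2^{-m-1}$, each $\phi_R$ is affine in every variable separately. So the average of $\sum_R \phi_R$ over $\Gamma$ equals its integral, which is $2^{-d}M$. The sum never exceeds $M$, so it is at least $2^{-d-1}M$ on a proportion $\geq 2^{-d-1}$ of $\Gamma$. Let $Y_0$ be the set of such points in $Y$. Then $\card Y_0 \geq 2^{-d-2}\card\Gamma$. Define
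\[ v(x) := 2^{d+1}M^{-1/2}(\phi_R(x))_{R \in \calR}, \qquad x \in Y_0. \]
This vector has at most $M$ non-zero entries, so $1 \leq |v(x)|^2 \leq 4^{d+1}$, the lower bound following from the Cauchy--Schwarz inequality. Let $\Omega := v(Y_0)$, and let $\sigma$ be the law of $v(x)$ for $x$ uniform in $Y_0$.

To check \eqref{clusters}, fix $y \in Y_0$. Given $x \in Y_0$, let $k_i$ be the largest $k \in \{0,\ldots,m\}$ such that $x_i$ and $y_i$ lie in a common dyadic interval of length $2^{-k}$. We measure the clustering of $x$ and $y$ by the \emph{depth}
\[ j(x) := k_1 + \cdots + k_d - m. \]
At most $(m+1)^{d-1}$ vectors $(k_1,\ldots,k_d)$ give a prescribed depth $j$, and each of them occurs for a proportion at most $2^{-m-j}$ of the points of $\Gamma$. Consequently,
\begin{equation}\label{depth} \PP\{j(x) = j\} \lesssim M2^{-m-j}. \end{equation}

The boxes of $\calR$ containing both $x$ and $y$ correspond to the integer vectors $(r_1,\ldots,r_d)$ with $0 \leq r_i \leq k_i$ and $\sum_i r_i = m$. There are none if $j(x) < 0$. If $j(x) = j \geq 0$, then $0 \leq k_i - r_i \leq \min\{j,m\}$ for each $i$, so there are at most $(\min\{j,m\} + 1)^{d-1}$ of them. It follows that
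\[ 0 \leq \ip{v(x)}{v(y)} \lesssim \Big( \frac{\min\{j,m\} + 1}{m+1} \Big)^{d-1}. \]
We use this in two ways. First, the inner product is $\lesssim (j+1)^{d-1}/M$. Second, since $d \geq 2$ and the fraction is at most one, the inner product is at most $C_0(j+1)/m$ for some $C_0 = C_0(d)$. Choose $\lambda := m/(2C_0)$. Then \eqref{depth} gives
\[ \int \ip{v}{v(y)}^2e^{\lambda|\ip{v}{v(y)}|} \, d\sigma(v) \lesssim \sum_{j \geq 0} M2^{-m-j} \cdot \frac{(j+1)^{2d-2}}{M^2} \cdot e^{j/2} \lesssim \frac{1}{n}, \]
because $e^{1/2} < 2$. For large $m$, Lemma \ref{mainLemma} therefore applies with $B = 4^{d+1}$, $\lambda \sim m$ and $D \sim n$. It remains to note that $\|a\|_\Omega \leq 2^{d+1}M^{-1/2}\|a\|_Y$. \end{proof}

\begin{proof}[Proof of Theorem \ref{main}] In view of \eqref{upper}, only the lower bound is needed. As $\Lambda_d$ is positive and non-increasing, we may assume that $\epsilon$ is small.

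Represent $W(x)$ as the integral of $\1_{[0,x]}$ against white noise. The functions $2^{m/2}h_R$, $R \in \calR$, are orthonormal, so their white noise integrals form a standard Gaussian vector $g = (g_R)_{R \in \calR}$. By \eqref{tent}, we have $\E[W(x)g_R] = 2^{-m/2-d}\phi_R(x)$. Hence
\[ W = 2^{-m/2-d}\sum_{R \in \calR} g_R\phi_R + W', \]
where $W'$ is independent of $g$. Condition on the values of $W'$ on $\Gamma$. The vectors $g$ for which $\max_\Gamma|W| \leq \epsilon$ then form a set of $\|\cdot\|_\Gamma$-diameter at most $2^{m/2+d+1}\epsilon$. By (G2),
\[ \PP\{\sup|W| \leq \epsilon\} \leq \gamma\{a : \|a\|_\Gamma \leq 2^{m/2+d+1}\epsilon\}. \]
Take the largest $m$ such that $2^{m/2+d+1}\epsilon \leq c\sqrt{mM}$. Then $2^m \sim \epsilon^{-2}m^d$ and $m \sim \log(1/\epsilon)$. Lemma \ref{tentLemma} yields
\[ \Lambda_d(\epsilon) \geq cM2^m \sim \epsilon^{-2}m^{2d-1} \sim \epsilon^{-2}\log^{2d-1}(1/\epsilon). \qedhere \]
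\end{proof}

\section{Proof of Theorem \ref{mainDisc}}\label{discSection}

The upper bounds are those of \cite{Ni} and \cite{MWW}. Since both discrepancies are at least one, it is enough to prove the lower bounds for large $N$.

\subsection{Rounding} Let $X$ be a set of $N$ points, and let $\calF$ be a family of subsets of $X$ with $X \in \calF$. For $z \in \R^X$, write $z(F) := \sum_{p \in F}z(p)$ and $\|z\|_{\calF} := \max_{F \in \calF}|z(F)|$. The \emph{hereditary discrepancy} of $\calF$ is the least number $H$ such that every subset of $X$ is the support of some $\chi \in \{-1,0,1\}^X$ with $\|\chi\|_{\calF} \leq H$.

A theorem of Lov\'asz, Spencer and Vesztergombi \cite{LSV} states that for each $u \in [0,1]^X$ there is $u' \in \{0,1\}^X$ with $\|u - u'\|_{\calF} \leq H$. It has the following consequence.

\begin{lemma}\label{cover} For every $\delta > 0$ there is $C_\delta$, depending only on $\delta$, such that $\{z \in \R^X : \|z\|_1 \leq N\}$ can be covered by at most $e^{\delta N}$ closed sets of $\|\cdot\|_{\calF}$-diameter at most $C_\delta H$.
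\end{lemma}

\begin{proof} Choose $L \geq 2$ with $4(1 + \log L)/L \leq \delta$, and put $C_\delta := 4L$. If $H \geq N/L$, a single set will do, so assume that $H < N/L$.

Let $\|z\|_1 \leq N$, and let $z^{\pm}$ be the positive and negative parts of $z$. Rounding the fractional parts of $z^{\pm}/L$, we find non-negative integer vectors $u^{\pm}$ with $\|z^{\pm}/L - u^{\pm}\|_{\calF} \leq H$. Thus
\[ \|z - L(u^+ - u^-)\|_{\calF} \leq 2LH. \]
Since $X \in \calF$, we also have $\|u^{\pm}\|_1 \leq 2N/L$. The sum of $L^{-\|u\|_1}$ over all non-negative integer vectors $u$ is $(1 - 1/L)^{-N} \leq e^{2N/L}$. So there are at most $(eL)^{2N/L}$ possibilities for each of $u^{\pm}$, and at most $e^{\delta N}$ for the pair. \end{proof}

\subsection{Boxes} We keep the notation of Section \ref{sheetSection}, including the constant $c$ of Lemma \ref{tentLemma}. Two large integers will be fixed below, first $J$ and then $A$, both depending only on $d$. Implicit constants do not depend on $J$ or $A$ until the last paragraph. Let $m$ be large in terms of $J$ and $A$, and put $N := An$. The plan is to find an $N$-point set on which box sums imitate sums of tents.

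The products of $d$ factors from $\{1\} \cup \{h_I\}$, one in each variable, form an orthogonal basis of $L^2([0,1)^d)$. Say that such a product has \emph{level} $l$ if its support has volume $2^{-l}$. Let $U$ be the span of the products of level less than $m - J$. There are $\lesssim (l+1)^{d-1}2^l$ products of level $l$, so
\begin{equation}\label{dimU} \dim U \lesssim 2^{-J}n. \end{equation}
For $y \in \Gamma$, let $w_y$ be $\1_{[0,y]}$ minus its orthogonal projection to $U$. Only $\lesssim (l+1)^{d-1}$ products of level $l$ have a non-zero integral over $[0,y]$, and each of them contributes at most $2^{-l}$ to Parseval's sum. Hence
\[ \|w_y\|_2^2 \lesssim \sum_{l \geq m - J}(l+1)^{d-1}2^{-l} \lesssim 2^{J-m}M. \]
Moreover, $\int h_Rw_y = 2^{-m-d}\phi_R(y)$ for $R \in \calR$, since $h_R$ is orthogonal to $U$.

Let $X$ consist of $N$ independent uniform points of $[0,1)^d$. The errors
\[ e_R(y) := \sum_{p \in X}h_R(p)w_y(p) - 2^{-d}AM\phi_R(y) \]
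have mean zero, and
\[ \E\sum_{R \in \calR}e_R(y)^2 \leq N\sum_{R \in \calR}\int_R w_y^2 = NM\|w_y\|_2^2 \lesssim 2^JAM^3. \]
Fix a set $X$ of $N$ distinct points for which this bound holds on average over $y \in \Gamma$. Remove from $\Gamma$ the points where the sum exceeds $2^{d+2}$ times its average. The remaining set $Y$ is large enough for Lemma \ref{tentLemma}, and
\begin{equation}\label{error} \sum_{R \in \calR}e_R(y)^2 \lesssim 2^JAM^3, \qquad y \in Y. \end{equation}
Let $\calF := \{X \cap [0,y] : y \in [0,1]^d\}$, and let $H$ be its hereditary discrepancy.

For $a \in \R^{\calR}$, define $z_a \in \R^X$ by $z_a(p) := \sum_R a_Rh_R(p)$. The subspace
\[ E := \Big\{ a \in \R^{\calR} : \sum_{p \in X}z_a(p)u(p) = 0 \text{ for all } u \in U \Big\} \]
has codimension at most $\dim U$. For $a \in E$ and $y \in \Gamma$,
\begin{equation}\label{imitate} z_a(X \cap [0,y]) = \sum_{p \in X}z_a(p)w_y(p) = 2^{-d}AM\sum_{R}a_R\phi_R(y) + \sum_R a_Re_R(y). \end{equation}
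Put $K := \{a : \|a\|_Y \leq \frac{c}{2}\sqrt{mM}\}$. Since $\gamma = \gamma_E \times \gamma_{E^\perp}$, Lemma \ref{tentLemma} gives
\begin{equation}\label{product} \gamma_E(K \cap E) \cdot \gamma_{E^\perp}(K \cap E^\perp) \leq \gamma(2K) \leq e^{-cn}. \end{equation}

Consider first the second factor. By (G4), the $\gamma_{E^\perp}$-expectation of $\|a\|_Y$ is $\lesssim \sqrt{mM}$. So $\gamma_{E^\perp}(C_1K \cap E^\perp) \geq 1/2$ for some $C_1 = C_1(d) \geq 1$. By (G3) and \eqref{dimU}, we may fix $J = J(d)$ so that
\[ \gamma_{E^\perp}(K \cap E^\perp) \geq \tfrac12C_1^{-\dim U} \geq \tfrac12e^{-cn/4}. \]
For large $m$, it now follows from \eqref{product} that
\begin{equation}\label{small} \gamma_E(K \cap E) \leq 2e^{-3cn/4} < \tfrac12e^{-cn/4}. \end{equation}

Next, let $a$ have law $\gamma_E$. Each $z_a(p)$ has variance at most $M$. By Markov's inequality, (G4) and \eqref{error}, the bounds
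\[ \|z_a\|_1 \leq 4N\sqrt{M} \quad \text{and} \quad \max_{y \in Y}\Big|\sum_R a_Re_R(y)\Big| \lesssim \sqrt{2^JAmM^3} \]
hold simultaneously with probability at least $1/2$. Apply Lemma \ref{cover}, with $\delta := c/(4A)$, to the vectors $z_a/(4\sqrt{M})$. We obtain a closed set $G \subset E$ with $\gamma_E(G) \geq \frac12e^{-cn/4}$, on which both bounds hold, and such that $\|z_a - z_{a'}\|_{\calF} \leq 4\sqrt{M}C_\delta H$ for $a,a' \in G$. By \eqref{imitate},
\[ \|a - a'\|_Y \lesssim \sqrt{mM}\Big( \frac{C_\delta H}{AM\sqrt{m}} + \sqrt{2^J/A} \Big), \qquad a,a' \in G. \]
On the other hand, \eqref{small} and (G2) force the $\|\cdot\|_Y$-diameter of $G$ to exceed $\frac{c}{2}\sqrt{mM}$. So the expression in brackets is at least some $c_1 = c_1(d) > 0$.

Fix $A$ so that $\sqrt{2^J/A} \leq c_1/2$. Now $A$ and $\delta$ depend only on $d$, and we conclude that
\[ \disc(AM2^m,\textup{boxes}) \geq H \gtrsim M\sqrt{m} \sim m^{d-1/2} \]
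for all large $m$. Since $\disc(N,\textup{boxes})$ is non-decreasing in $N$, this proves the first half of the theorem.

\subsection{Balls} Let $q$ be a large integer, and let
\[ X := \{1,\ldots,q\}^{d-1} \times \{0,\ldots,2dq\}, \qquad N := \card X \sim q^d. \]
For $\omega = (\alpha,\beta,\tau) \in (0,\infty) \times \R^{d-1} \times \R$, put $P_\omega(x) := \alpha|x|^2 + \beta \cdot x + \tau$. Let $\calF$ consist of the sets $\{(x,t) \in X : t \geq P_\omega(x)\}$, and let $H$ be its hereditary discrepancy.

By decreasing $\tau$ slightly, we can define any member of $\calF$ by a paraboloid which misses $X$. For small $\eta > 0$, the same set is then given by $t \geq P_\omega(x) + \alpha\eta^2t^2$. In the coordinates $(x,\eta t)$, this inequality describes a ball, provided that the set is non-empty. One value of $\eta$ serves the whole finite family $\calF$, so $\disc(N,\textup{balls}) \geq H$.

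We apply Lemma \ref{mainLemma} to signed neighbourhoods of paraboloids. Let $\omega$ be uniform in $(0,1/q] \times [0,1]^{d-1} \times [0,q]$, and define $u_\omega \in \R^X$ by
\[ u_\omega(x,t) := \psi(t - P_\omega(x)), \qquad \psi := \sum_{j=0}^d(-1)^j\binom{d}{j}\1_{[j,j+1)}. \]
Here $0 \leq P_\omega(x) \leq (2d-1)q$, so $|u_\omega|^2 = \binom{2d}{d}q^{d-1} =: V$. Let $\Omega$ be the finite set of unit vectors $v_\omega := V^{-1/2}u_\omega$, and let $\sigma$ be the law of $v_\omega$. Each $u_\omega$ is a linear combination of indicators of members of $\calF$, with coefficients of total size at most $2^{d+1}$. Thus
\begin{equation}\label{compare} \|z\|_\Omega \leq 2^{d+1}V^{-1/2}\|z\|_{\calF}, \qquad z \in \R^X. \end{equation}

To check \eqref{clusters}, fix $\omega' = (\alpha',\beta',\tau')$, and write
\[ \ip{u_\omega}{u_{\omega'}} = \sum_x f_x(P_\omega(x)), \qquad f_x(r) := \sum_t u_{\omega'}(x,t)\psi(t - r). \]
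Note that $|\widehat{f_x}(\xi)| \leq 2^d|\widehat{\psi}(\xi)| \lesssim \min\{|\xi|^d,|\xi|^{-1}\}$. For fixed $\alpha$, Plancherel's theorem in $\tau$ gives
\[ \E_{\beta,\tau}\ip{u_\omega}{u_{\omega'}}^2 \leq \frac1q\int_{\R}\int_{[0,1]^{d-1}}\Big|\sum_x\widehat{f_x}(\xi)e^{2\pi i\xi(\alpha|x|^2 + \beta \cdot x)}\Big|^2 \, d\beta \, d\xi. \]
The integrand has period $1/|\xi|$ in each coordinate of $\beta$. Enlarge $[0,1]$ to a whole number of periods, of total length at most $1 + 1/|\xi|$, and use orthogonality. The right side is then at most
\[ \frac1q\int_{\R}(1 + 1/|\xi|)^{d-1}\sum_x|\widehat{f_x}(\xi)|^2 \, d\xi \lesssim q^{d-2}. \]
Therefore, for every fixed $\alpha$,
\begin{equation}\label{bessel} \E_{\beta,\tau}\ip{v_\omega}{v_{\omega'}}^2 \lesssim q^{-d}. \end{equation}

Take $\lambda := \frac12\log q$. Suppose first that $|\alpha - \alpha'| \geq q^{-3/2}$. On each line parallel to the $x_1$-axis, the set where $|P_\omega - P_{\omega'}| \leq d + 1$ consists of at most two intervals, of total length $\lesssim q^{3/4}$. Only such $x$ contribute to the inner product. So $|\ip{v_\omega}{v_{\omega'}}| \lesssim q^{-1/4}$, and the exponential in \eqref{clusters} is $\lesssim 1$. The remaining values of $\alpha$ have probability at most $2q^{-1/2}$, and for them the exponential is at most $e^\lambda = q^{1/2}$. Together with \eqref{bessel}, this proves \eqref{clusters} with $D \sim N$.

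By Lemma \ref{mainLemma} and \eqref{compare}, there is $c_2 = c_2(d) > 0$ such that
\[ \gamma\{z \in \R^X : \|z\|_{\calF} \leq c_2\sqrt{V\log q}\} \leq e^{-c_2N}. \]
However, $\gamma\{z : \|z\|_1 \leq 2N\} \geq 1/2$. So Lemma \ref{cover} with $\delta := c_2/2$, followed by (G2), gives
\[ \gamma\{z \in \R^X : \|z\|_{\calF} \leq 2C_\delta H\} \geq \tfrac12e^{-c_2N/2}. \]
For large $q$, these two estimates imply that
\[ H \gtrsim \sqrt{V\log q} \sim N^{\frac12-\frac{1}{2d}}\sqrt{\log N}. \]
Monotonicity in $N$ completes the proof of Theorem \ref{mainDisc}. \qed

\section{Open problems}

\begin{itemize}
\item Lemma \ref{tentLemma} allows an exponentially small set of exceptional coefficients. Can the method say anything about individual coefficient vectors, and so about the small ball inequality conjectured in \cite{BL,BLV}?
\item The proof of Theorem \ref{mainDisc} shows that some subset of $X$ has large discrepancy, without identifying it. Are there explicit examples? Do $N$ independent uniform points in $[0,1]^d$ attain both bounds with high probability, for every $d \geq 2$?
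\end{itemize}

\end{document}
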